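# Convergence in law of the maximum of the Riemann zeta function down to the microscopic distance from the critical line

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\tau$ be uniform on $[T,2T]$ and let $\sigma=1/2+\delta/\log T$. Ouimet (2026) obtained a Gumbel limit for the recentered maximum of $\log|\zeta(\sigma+i\tau+ih)|$ over $|h|\le(\log T)^\theta$, when $\theta>0$ and $\delta$ lies between two powers of $\log\log T$ with exponents above $9/2$. We prove convergence in law for every $\theta>-1$ whenever $\delta=(\log T)^{o(1)}$ tends to infinity, however slowly. The limit is Gumbel for $\theta>0$ and randomly shifted Gumbel for $\theta\le0$. The result is unconditional for $\theta<3$. For $\theta\ge3$, one of its two inequalities uses either the Riemann hypothesis or $\delta\ge16(\theta+2)\log\log T$. On the critical line itself, we deduce that the recentered maximum is tight for $-1<\theta<3$, and for all $\theta>-1$ under the Riemann hypothesis.

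## 1. Introduction

### 1.1. Maxima on the critical line

Let $\tau$ be uniform on $[T,2T]$ under $\mathsf P$, write $t=\log\log T$, and let $T\to\infty$. The typical size of $\log|\zeta(1/2+i\tau)|$ is $\sqrt t$ (Selberg, 1946), whereas
$$\mathcal M_T(\theta)=\max_{|h|\le(\log T)^\theta}\log|\zeta(1/2+i\tau+ih)|,\qquad\theta>-1,$$
has order $t$. Fyodorov, Hiary and Keating (2012) predicted that $\mathcal M_T(0)-t+\frac34\log t$ converges to a randomly shifted Gumbel law. The leading order is due to Najnudel (2018) and Arguin et al. (2019), and tightness to Arguin, Bourgade and Radziwiłł (2020, 2023).

For $\theta\neq0$, Arguin, Ouimet and Radziwiłł (2021) found the leading order and conjectured the finer behavior. Upper bounds to bounded order were proved by Arguin and Bailey (2023) for $0<\theta<3$, by Arguin, Bailey and Roberts (2026) for all $\theta>0$ under the Riemann hypothesis (RH), and by Arguin and Hamdan (2026) for $\theta<0$. We know of no earlier matching lower bound for any $\theta\ne0$. Amzallag et al. (2024) conjectured a Gumbel limit for $\theta>0$.

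### 1.2. Limiting laws

Limiting laws are known for branching random walks (Aïdékon, 2013), the planar Gaussian free field (Bramson, Ding and Zeitouni, 2016), and circular ensembles (Paquette and Zeitouni, 2025). For $\zeta$, the closest result is Theorem 2.1 of Ouimet (2026). It gives a Gumbel limit on the line $\sigma=1/2+\delta/\log T$ when $\theta>0$ and $t^{\phi+1}\le\delta\ll t^{\Phi}$ with $\phi>7/2$.

The present paper replaces this condition by $\delta\to\infty$ and covers all $\theta>-1$. This is the natural boundary of the model with independent prime phases: for fixed $\delta$, the mean square of $\zeta(\sigma+i\tau)$ already differs from that of the model by the factor $1-e^{-2\delta}$. For bounded $\delta$ we do not prove convergence in law. On the critical line we obtain tightness only.

### 1.3. Organization

Section 2 states the results. Section 3 compares the arithmetic, Haar and Gaussian laws under a class of weights, and Section 4 estimates $\zeta$ under these weights. Section 5 studies high points, Section 6 proves the limiting laws, and Section 7 treats the critical line.

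## 2. Parameters, notation, and the main results

### 2.1. Parameter assumptions

Let $\sigma=1/2+\eta$, $\ell=2\eta$ and $\delta=\eta\log T$. Throughout, $\eta\to0$ and $\delta\to\infty$. The interval is $[-H,H]$, and $N=2H/\ell$. There are two regimes.

* **(E)** Put $H_0=1$ and $s=\log(1/\ell)$, and assume $s^{-1}\log H\to\theta\in(0,\infty)$. Set $m=\sqrt{1+\theta}$.
* **(B)** Either $H$ is constant or $H\to0$. Put $H_0=H$, and assume $s=\log(H/\ell)\to\infty$. Set $m=1$.

In both cases $\beta=2m$. If $\delta=(\log T)^{o(1)}$ and $H=(\log T)^\theta$, then (E) holds for $\theta>0$ and (B) holds for $-1<\theta\le0$.

### 2.2. Maxima and recentering

Let $M_T=\max_{|h|\le H}\log|\zeta(\sigma+i\tau+ih)|$. If $H\to0$, put
$$G_T=-\sum_{\log p\le1/H}\log|1-p^{-1/2-i\tau}|,\qquad\widehat G_T=\frac{G_T}{\sqrt{\frac12\log(1/H)}}.$$
Otherwise put $G_T=\widehat G_T=0$. Define
$$u_T=\sqrt{s\log N}-\frac{\log(4\pi\log N)-2\log\mathfrak a(m)}{4\sqrt{s^{-1}\log N}}\ \text{ in (E)},\qquad u_T=s-\tfrac34\log s\ \text{ in (B)}.$$
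Here $\mathfrak a(m)=\prod_p(1-1/p)^{m^2}\,\mathsf E|1-Up^{-1/2}|^{-2m}$, with $U$ uniform on the unit circle.

For independent Brownian motions $B_1,B_2$, the local profile of Ouimet (2026) is
$$D(v)=\int_0^\infty\frac{e^{-\xi/2}}{\sqrt{2\xi}}\{(\cos v\xi-1)\,dB_1+\sin v\xi\,dB_2\}-\frac\beta4\log(1+v^2).$$
Put
$$\kappa_\theta=4\,\mathsf E\Big[\Big(\sup_{|v|\le1/8}e^{\beta D(v)}-\sup_{v\ge1/8}e^{\beta D(v)}\Big)_+\Big].$$

### 2.3. The main results

**Theorem 2.1 (Expanding intervals).** *In regime (E), $0<\kappa_\theta<\infty$, and for every real $x$,*
$$\limsup\mathsf P(M_T-u_T\le x)\le\exp(-\kappa_\theta e^{-\beta x}).$$
*The probability converges to the right-hand side under any one of the following conditions:* (i) $\theta<3$; (ii) *RH;* (iii) $\delta\ge16(\theta+2)t$.

**Theorem 2.2 (Bounded and shrinking intervals).** *In regime (B), there is a random variable $Z$, with $0<Z<\infty$ almost surely, such that for every real $x$,*
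$$\mathsf P(M_T-G_T-u_T\le x)\to\mathsf E\exp(-Ze^{-2x}).$$
*If $H$ is constant, the law of $Z$ depends only on $H$. If $H\to0$, it is a universal law, and $\widehat G_T$ converges jointly with the recentered maximum to an independent standard normal variable.*

**Corollary 2.3 (The critical line).** *Fix $\theta>-1$ and let $H=(\log T)^\theta$. Put $v_T=mt-\frac1{4m}\log t$ if $\theta>0$, and $v_T=(1+\theta)t-\frac34\log t$ otherwise. Then $\mathcal M_T(\theta)-G_T-v_T$ is bounded below in probability. It is tight if $\theta<3$ or if RH holds.*

**Remark 2.4.** Condition (iii) holds throughout the range of Ouimet (2026). There $u_T$ agrees with his recentering up to $o(1)$, by his Proposition 6.2. Hence Theorem 2.1 contains his limit theorem for $\zeta$, and the two constants $\kappa_\theta$ coincide. The proofs below do not use his results.

For $\theta>3$, weakening (iii) to allow some $\delta=o(t)$ would give, by (7.2), the leading-order upper bound for $\mathcal M_T(\theta)$. That bound is known only under RH. In Theorem 2.2, $Z$ is constructed as a limit of functionals of the small primes; we do not determine its tail.

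### 2.4. Outline and ideas

**Step 1. Transfer.** A positive function of the prime-block sums with Lipschitz logarithm is approximated, with small relative error, by a short Dirichlet polynomial. Truncation at a degree depending on the scale goes back to Harper (2013) and Heap, Radziwiłł and Soundararajan (2019). Arguin, Bourgade and Radziwiłł (2020) combined it with band-limited functions, barriers and twisted fourth moments. The new ingredient is a single approximation lemma for all such functions.

**Step 2. Return to $\zeta$.** Under any of these weights, $\zeta$ is close to a partial Euler product, and a moment of order larger than $\beta$ is bounded.

**Step 3. Count peaks.** High points obey a barrier, and each cluster is counted through its last exceedance (O'Brien, 1987). Factorial moments and local profiles are used as in Ouimet (2026). Conditioning on a coarse field follows Bramson, Ding and Zeitouni (2016).

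## 3. Weighted comparison of three laws

### 3.1. Blocks, forms, and weights

Under $\mathsf P$, put $U_p=p^{-i\tau}$. Under the Haar law $\mathsf P_{\rm H}$, the $U_p$ are independent and uniform on the unit circle. Let $n=\lfloor s\rfloor$ and $\gamma=s/n$. For $j\in\mathbb Z$, set
$$\log X_j=e^{\gamma j}/H_0,\qquad L_j=\log T/\log X_j=2\delta e^{\gamma(n-j)}.$$
*Block $j$* consists of the primes in $(X_{j-1},X_j]$; empty blocks are ignored. Define
$$\mathcal S_j(z)=\sum_{p\le X_j}\sum_{k\le\log\delta}\frac{U_p^k}{kp^{k(1/2+z)}},\qquad S_j(h)=\Re\mathcal S_j(ih),\qquad Y_j=S_j-S_{j-1}.$$
The omitted prime powers contribute $o(1)$ uniformly for $\Re z\ge0$. When $H\to0$, we therefore replace $G_T$ by $S_0(0)$.

Fix $x$ and put $u=u_T+x$. For $|h|\le2H$ and $0\le j\le n$, define
$$V_j(h)=S_j(h)-G_T-ju/n,\qquad\Gamma_h(v)=\log|\zeta(\sigma+i\tau+ih+i\ell v)|-G_T-u.$$
Let $\mathcal G_j(h)$ be the event that
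$$|Y_i(h')|+|Y_i'(h')|/\log X_i\le L_i^{1/8}\quad\text{for all }i\le j\text{ and }|h'-h|\le2/\log X_i.$$

We use the following terminology.

* A *form* is a finite sum $F=\sum_pF_p(U_p)$ of Haar-centered terms with $\|F_p\|_\infty\ll p^{-1/2}$. Its part $F^{(j)}$ in block $j$ is sub-Gaussian under $\mathsf P_{\rm H}$, with parameter $a_j=(\sum_{p\text{ in block }j}\|F_p\|_\infty^2)^{1/2}\ll1$. Put $\|F\|=\sum_ja_j$.
* A form is *short* if it uses only blocks $j\le n+\Delta$, with $\Delta$ fixed, and each $F_p$ is a trigonometric polynomial of degree at most $\log\delta$.
* Given real short forms $F_1,\dots,F_d$, a *weight* is a positive function $f$ of the numbers $F_a^{(j)}$ such that $\log f$ is $K$-Lipschitz in the $\ell^1$ norm. Its *tame event* is $\{|F_a^{(j)}|\le L_j^{1/7}\text{ for all }a,j\}$.
* A *negligible factor* is a product $\Omega=\prod_j(1+\varepsilon_j)$, where $\varepsilon_j\ge0$ depends only on block $j$ and $\sum_j\|\varepsilon_j\|_q\to0$ for each fixed $q$. Norms are taken under $\mathsf P_{\rm H}$. A product of two negligible factors is negligible.

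The parameters $d,K,\Delta$ stay fixed as $T\to\infty$, and all estimates are uniform given them. If a weight depends only on $V_0(h),\dots,V_j(h)$, its tame event contains $\mathcal G_j(h)$.

**Lemma 3.1 (Haar estimates under a weight).** *Let $f$ be a weight, and let $g_j\ge0$ depend only on block $j$. For any set $\mathcal J$ of blocks,*
$$\mathsf E_{\rm H}\Big[f\prod_{j\in\mathcal J}g_j\Big]\le\mathsf E_{\rm H}f\cdot\prod_{j\in\mathcal J}\big(C\|g_j\|_2\big).$$
*Consequently, for a real form $F$ and a negligible factor $\Omega$,*
$$\mathsf E_{\rm H}[f\Omega e^F]\ll e^{C\|F\|}\mathsf E_{\rm H}f,\qquad\mathsf E_{\rm H}[f|F|]\ll\|F\|\,\mathsf E_{\rm H}f,\qquad\mathsf E_{\rm H}[f(\Omega-1)]=o(\mathsf E_{\rm H}f).\tag{3.1}$$

*Proof.* Let $f_0$ be $f$ with the coordinates in $\mathcal J$ set to zero, and let $Q_j=K\sum_a|F_a^{(j)}|$. Then
$$f_0\prod_{j\in\mathcal J}e^{-Q_j}\le f\le f_0\prod_{j\in\mathcal J}e^{Q_j}.$$
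Independence and the Cauchy–Schwarz inequality give the first claim, with $C=\sup_j\|e^{Q_j}\|_2/\mathsf E_{\rm H}e^{-Q_j}$. For (3.1), expand the products and use $\|e^{F^{(j)}}-1\|_2\ll a_j$. ∎

### 3.2. Polynomial approximation

A trigonometric polynomial in the phases becomes $\sum c_{k,l}(k/l)^{-i\tau}$ under $\mathsf P$, with $(k,l)=1$. Its *length* is the largest $kl$ that occurs. If $Q$ has length at most $T^{1/3}$, its frequencies are $T^{-2/3}$-separated. The mean-value theorem of Montgomery and Vaughan (1974) then gives
$$\mathsf E|Q|^2=(1+o(1))\,\mathsf E_{\rm H}|Q|^2.\tag{3.2}$$

**Lemma 3.2 (Relative approximation).** *Let $f$ be a weight, or more generally the exponential of a complex $K$-Lipschitz function of the $F_a^{(j)}$. There are a trigonometric polynomial $P_f$ of length $T^{o(1)}$ and a negligible factor $\Omega$ such that*
$$|P_f-f|\le|f|(\Omega-1).$$
*On the tame event, $\Omega=1+o(1)$. The polynomial involves only the blocks on which $f$ depends, and is real if $f$ is.*

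*Proof.* **Step 1. One coordinate.** For a large integer $q$, let $\varphi(z)=c_q(\sin z/z)^{2q}$ be normalized to have integral one, so that $c_q\asymp\sqrt q$. Let $\tilde\varphi$ be its Taylor polynomial of degree $q^3$. The coefficients are majorized by those of $c_qe^{2qz}$, so
$$|\varphi(z)-\tilde\varphi(z)|\le c_qe^{6q|z|-q^3}.$$
Define the signed measure $\vartheta_y(dw)=\mathbf 1_{\{|w|\le q\}}\tilde\varphi(y-w)\,dw$, which is polynomial in $y$.

We have $\varphi(z)\le c_qe^{-qz^2/3}$ for $|z|\le2$, and $\varphi(z)\le c_q|z|^{-2q}$ for $|z|\ge2$. Hence $\int_{|z|\le2q}\varphi(z)(e^{K|z|}-1)\,dz\ll q^{-1/2}$, and $\varphi$ has exponentially small mass outside $[-q/2,q/2]$. It follows that
$$|\vartheta_y(\mathbb R)-1|\le\varepsilon(y),\qquad\int e^{K|w-y|}\,|\vartheta_y|(dw)\le1+\varepsilon(y),$$
where
$$\varepsilon(y)=Cq^{-1/2}+e^{3K|y|}\mathbf 1_{\{|y|>q/2\}}+e^{Cq(q+|y|)-q^3}.$$
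This is $O(q^{-1/2})$ for $|y|\le q/2$. It is also $O(q^{-1/2})$ in every fixed $L^p$ norm when $y$ is sub-Gaussian with bounded parameter.

**Step 2. All coordinates.** In block $j$, take $q=q_j=\lceil L_j^{1/6}\rceil$. With $y_{a,j}=F_a^{(j)}$, set
$$P_f=\int f(\mathbf w)\prod_{a,j}\vartheta_{y_{a,j}}(dw_{a,j}),\qquad\Omega_0=\prod_{a,j}(1+\varepsilon(y_{a,j})).$$
We have $|f(\mathbf w)-f(\mathbf y)|\le|f(\mathbf y)|(e^{K\|\mathbf w-\mathbf y\|_1}-1)$, and the mass of the product measure is within $\Omega_0-1$ of one. Thus $|P_f-f|\le3|f|(\Omega_0-1)$.

Take $\Omega=\Omega_0^3$. It has the stated properties because $\sum_jq_j^{-1/2}\ll\delta^{-1/12}$. The logarithm of the length of $P_f$ is at most
$$d\log\delta\sum_jq_j^3\log X_j\ll\delta^{-1/2}\log\delta\cdot\log T.\qquad∎$$

For a weight $f$, define the measure $\mathsf Q_f=(P_{\sqrt f})^2\,\mathsf P/\mathsf E_{\rm H}f$.

**Proposition 3.3 (Arithmetic transfer).** *The measure $\mathsf Q_f$ has mass $1+o(1)$, and the following hold.*

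(a) *On the tame event, $f\,d\mathsf P=(1+o(1))\,\mathsf E_{\rm H}f\,d\mathsf Q_f$.*

(b) *For fixed $q$, $\mathsf Q_f[F^{2q}]\ll1$ for real short forms with $\|F\|\ll1$, and $\mathsf Q_f(\mathcal G_j(h)\setminus\mathcal G_{j+1}(h))\ll L_j^{-q}$ for $j<n$. The event $\mathcal G_n(h)$ and every tame event have mass $1-o(1)$.*

(c) *If $\chi$ is a bounded Lipschitz function of the block values of finitely many real short forms, then $\mathsf Q_f[\chi]=\mathsf E_{\rm H}[f\chi]/\mathsf E_{\rm H}f+o(1)$.*

*Proof.* The mass and the moment bound follow from (3.1), (3.2) and Lemma 3.2, which also gives (a). The supremum defining $\mathcal G_j(h)$ is controlled by the fundamental theorem of calculus, since $Y_i^{(k)}(h')/(\log X_i)^k$ is a short form of bounded norm for $k\le2$. Markov's inequality then proves (b).

For (c), we may assume $1\le\chi\le2$, so that $f\chi$ is a weight. The common tame event has mass $1-o(1)$ under both $\mathsf Q_f$ and $\mathsf Q_{f\chi}$. On it, $(P_{\sqrt{f\chi}})^2=(1+o(1))\chi(P_{\sqrt f})^2$. ∎

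**Lemma 3.4 (Gaussian replacement).** *Let $\Sigma_j$ be the Haar covariance of $(F_a^{(j)})_a$. For $j$ in any set $\mathcal J$, replace these vectors by independent centered Gaussian vectors with bounded covariances $\Sigma_j'$. This multiplies $\mathsf E_{\rm H}f$ by*
$$\exp\Big\{O\Big(\sum_{j\in\mathcal J}\big(X_{j-1}^{-1/2}+\|\Sigma_j-\Sigma_j'\|\big)^{1/3}\Big)\Big\}.$$

*Proof.* Replace one block at a time, conditionally on the others. As a function $g$ of that block, the weight has expectation $\asymp g(0)$ under both laws. Mollifying $g$ at a scale $a\le1$ changes it by a factor $1+O(a)$, and makes its second and third derivatives $O(a^{-2}g)$.

Lindeberg's replacement prime by prime, followed by Gaussian interpolation between the two covariances, gives the relative error
$$O\Big(a+a^{-2}\Big(\sum_{p>X_{j-1}}p^{-3/2}+\|\Sigma_j-\Sigma_j'\|\Big)\Big).$$
Optimize in $a$. ∎

## 4. The zeta function under a weight

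Write $\zeta_X(z)=\prod_{p\le X}(1-U_pp^{-1/2-z})^{-1}$ and $\zeta^>(z)=\zeta(z)\prod_{p\le X}(1-p^{-z})$. By Mertens' theorem,
$$\zeta^>(1+z)\ll\frac1{|z|\log X}\qquad\text{when }|z|\log X\ll1.\tag{4.1}$$

In this section, $Q$ is a trigonometric polynomial of length $T^{o(1)}$ in the primes up to $X$. The sum of the moduli of its coefficients is at most $T^{o(1)}\|Q\|_2$. In every application, $\|Q\|_2\ll(\log T)^{O(1)}\mathsf E_{\rm H}f$, so errors of size $T^{-c}\|Q\|_2$ are negligible. A common vertical shift of size $O(H+1)$ is absorbed by translating $\tau$.

### 4.1. Local approximation

**Proposition 4.1.** *For fixed $R,\varepsilon>0$, uniformly in $h$ and in the weight $f$,*
$$\lim_{\Delta\to\infty}\limsup_{T\to\infty}\mathsf Q_f\Big(\sup_{|v|\le R}\big|\Gamma_h(v)+G_T+u-\Re\mathcal S_{n+\Delta}(\eta+ih+i\ell v)\big|>\varepsilon\Big)=0.$$

*Proof.* **Step 1. Twisted means.** Take $X=X_{n+\Delta}$ and $|z-\eta-ih'|\le\eta/2$, where $|h'-h|\le R\ell$. Put $\sigma'=1/2+\Re z$, and abbreviate $\zeta=\zeta(1/2+z+i\tau)$. The approximation $\zeta=\sum_{k\le T}k^{-1/2-z-i\tau}+O(T^{-1/2})$ gives
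$$\mathsf E[Q\zeta]=\mathsf E_{\rm H}[Q\zeta_X(z)]+O(T^{-1/3}\|Q\|_2).$$

Lemma 4 of Radziwiłł and Soundararajan (2017) states that, for coprime $k,l\le T$ and $1/2<\sigma'\le1$,
$$\mathsf E\big[(k/l)^{i\tau}|\zeta(\sigma'+i\tau)|^2\big]=\frac{\zeta(2\sigma')}{(kl)^{\sigma'}}+\frac{\zeta(2-2\sigma')}{(kl)^{1-\sigma'}}\,\mathsf E\Big(\frac\tau{2\pi}\Big)^{1-2\sigma'}+O(T^{-\sigma'+o(1)}\min(k,l)).$$
Summing over the monomials of $Q$ gives
$$\mathsf E[Q|\zeta|^2]=\zeta^>(2\sigma')\,\mathsf E_{\rm H}[Q|\zeta_X(z)|^2]+O(e^{-\delta})\,\zeta^>(2-2\sigma')\,\mathsf E_{\rm H}[Q|\zeta_X(-\bar z)|^2]+O(T^{-1/3}\|Q\|_2).$$

**Step 2. Mollification.** Let $P=P_{\sqrt f}$, and let $M$ be the approximant of $e^{-\mathcal S_{n+\Delta}(z)}$ from Lemma 3.2. By (3.1),
$$\mathsf E_{\rm H}[P^2|M\zeta_X(z)-1|^2]=o(\mathsf E_{\rm H}f).$$
The form $\log|\zeta_X(-\bar z)|-\Re\mathcal S_{n+\Delta}(z)$ has norm $O_\Delta(1)$. Hence (3.1) and (4.1) bound the second main term, with $Q=P^2|M|^2$, by $O_\Delta(e^{-\delta}\mathsf E_{\rm H}f)$. Expanding the square yields
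$$\mathsf Q_f|\zeta M-1|^2=\zeta^>(2\sigma')-1+o(1).$$
Since $\log\zeta^>(2\sigma')\ll\sum_{p>X}p^{-1-\eta}$, the right side tends to zero as $T\to\infty$ and then $\Delta\to\infty$.

By Proposition 3.3(b) and subharmonicity, the tame events of $M$ hold simultaneously for all $z$ in the disc, outside a set of mass $o(1)$. On their intersection, $M=(1+o(1))e^{-\mathcal S_{n+\Delta}(z)}$. The function $|\zeta e^{-\mathcal S_{n+\Delta}(z)}-1|^2$ is subharmonic, so its supremum on the concentric disc of radius $\eta/4$ is controlled by its average on the disc. A bounded number of these smaller discs cover the segment. ∎

### 4.2. A moment of order larger than $\beta$

Let $\Xi_j(h)=\sup_{|v|\le1/8}|\zeta(\sigma+i\tau+ih+i\ell v)|\,e^{-S_j(h)}$.

**Proposition 4.2.** *Assume (B), or (E) with one of* (i)–(iii). *There are $b>\beta$ and an event $\mathcal N$ of probability $1-o(1)$ such that, for $0\le j\le n$ and any weight $f$ depending only on $V_0(h),\dots,V_j(h)$,*
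$$\mathsf E[f\,\Xi_j(h)^b;\,\mathcal G_j(h)\cap\mathcal N]\ll e^{C(n-j)}\mathsf E_{\rm H}f.$$

*Proof.* Take $b=4$ if $\beta<4$, and $b=\beta+1$ otherwise. By subharmonicity, it suffices to replace the supremum by $|\zeta(1/2+z+i\tau)|$, uniformly for $|z-\eta-ih|\le\eta/2$. Put $\theta=0$ in regime (B). Step 1 treats the case $\beta<4$, $\delta\le80t$. In every other case (ii) or (iii) holds, and Steps 2 and 3 apply.

**Step 1. The twisted fourth moment.** For $\mathbf z\in\mathbb C^4$, define
$$\mathcal D(\mathbf z)=\mathsf E_{\rm H}\Big[Q\,\zeta_X(z_1)\zeta_X(z_2)\overline{\zeta_X(\bar z_3)\zeta_X(\bar z_4)}\Big]\,\frac{\prod_{k\le2<l}\zeta^>(1+z_k+z_l)}{\zeta^>(2+z_1+z_2+z_3+z_4)}.$$
Fix a smooth $\omega\ge\mathbf 1_{[2/3,3]}$ supported in $[1/2,4]$. Theorem 1.1 of Hughes and Young (2010), summed over the monomials of $Q$, states that for $z_k\ll1/\log T$,
$$\frac1T\int\omega\Big(\frac\tau T\Big)Q\prod_{k\le2}\zeta(\tfrac12+z_k+i\tau)\prod_{l>2}\zeta(\tfrac12+z_l-i\tau)\,d\tau=\sum_{\mathcal I}\frac{\mathcal D(\mathbf z^{\mathcal I})}T\int\omega\Big(\frac\tau T\Big)\Big(\frac\tau{2\pi}\Big)^{-\sum_{k\in\mathcal I}z_k}d\tau+O(T^{-1/4+o(1)}\|Q\|_2).$$
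Here $\mathcal I$ ranges over the six subsets of $\{1,2,3,4\}$ that meet $\{1,2\}$ and $\{3,4\}$ equally often. The vector $\mathbf z^{\mathcal I}$ is obtained by exchanging and negating the selected shifts.

We need shifts of size $O(t/\log T)$. For one monomial, multiply the error by $(z_1-z_2)(z_3-z_4)\prod_{k\le2<l}(z_k+z_l)$. The product is holomorphic and $T^{O(1)}$ for $\max|z_k|\le1/10$. Apply the three-circles theorem on complex lines through the origin. The outer circle receives the exponent $O(\log t/t)$. The same error bound therefore holds on the torus
$$|z_k-\Re z|=3^k\eta/200,\qquad1\le k\le4,$$
where all six linear factors have size $\asymp\eta$.

Take $X=X_j$ and $Q=P^2$, where $P$ approximates $\sqrt f\,e^{-2S_j(h)}$, and absorb $\Im z$ by translation. On the torus, $\Re z_k>0$, so the powers of $\tau/2\pi$ are bounded. By (4.1), the quotient in $\mathcal D$ is $O(e^{4(n-j)})$. The logarithm of the modulus of the four Euler products, minus $4S_j(h)$, is a form of bounded norm. Hence (3.1) bounds each of the six terms by $O(e^{4(n-j)}\mathsf E_{\rm H}f)$.

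The maximum principle gives the same bound at the center of the torus. This proves the claim, since $Q\sim fe^{-4S_j(h)}$ on $\mathcal G_j(h)$.

**Step 2. A pointwise inequality.** Let $\mathcal N$ be the event that every zero $\rho$ with $a=\Re\rho-1/2>\eta/2$ satisfies $|\Im\rho-\tau|>(2H+2)T^{a/8}$. It always holds under RH. By Selberg (1946), there are $O(T^{1-a/4}\log T)$ zeros with $\Re\rho>1/2+a$ and $|\Im\rho|\le3T$. Under (iii), it follows that
$$\mathsf P(\mathcal N^c)\ll(H+1)e^{-\delta/16}\log T\to0.$$

On $\mathcal N$ we follow Soundararajan (2009). Let $2\le X\le T^{1/16}$, $z_0=1/2+z+i\tau$ and $z_1=z_0+1/\log X$. His unconditional Lemma 1, integrated horizontally, gives
$$\log|\zeta(z_1)|=\Re\Big(\mathcal P_X-\frac{(\zeta'/\zeta)(z_1)}{\log X}+\frac1{\log X}\sum_\rho\int_0^\infty\frac{X^{\rho-z_1-w}}{(\rho-z_1-w)^2}\,dw\Big)+O(1),$$
where
$$\mathcal P_X=\sum_{p^k\le X}\frac{\log(X/p^k)}{kp^{kz_1}\log X}.$$

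Let $\Sigma(w)=\sum\Re(w-\rho)^{-1}$, summed over the zeros with $\Re\rho\le1/2+\eta/2$. On $[z_0,z_1]$ we have $\Sigma\ge0$, and Hadamard's formula gives $\Re\zeta'/\zeta=\Sigma+O(\log T)$. These zeros contribute at most $e^{-1}\Sigma(z_1)/\log X$ to the integral term, which is absorbed by the preceding term.

The other zeros satisfy $|\Im(\rho-z_0)|\ge1$ and $X^a\le|\Im(\rho-z_0)|^{1/2}$, so they contribute $O(\log T/\log X)$. Integrating $\Re\zeta'/\zeta$ from $z_0$ to $z_1$, we obtain, for an absolute constant $C_0\ge1$,
$$\log|\zeta(z_0)|\le\Re\mathcal P_X+C_0\log T/\log X.\tag{4.2}$$

**Step 3. The tail.** Let $\Lambda$ be large, and suppose that $\log|\zeta(z_0)|-S_j(h)>\Lambda$ on $\mathcal G_j(h)\cap\mathcal N$. Then $\Lambda\le\log T$. Take $X=T^{4C_0/\Lambda}$, and let $i\le j$ be maximal with $X_i\le X$. On $\mathcal G_j(h)$, we have $S_j(h)-S_i(h)\ll\Lambda^{1/8}$.

Let $F$ be $\Re\mathcal P_X-S_i(h)$ with cubes and higher prime powers removed. Then (4.2) forces $F>\Lambda/2$.

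For $p\le X_i$, we have $\|F_p\|_\infty\ll p^{-1/2}(\eta+1/\log X)\log p+p^{-1}$. The remaining primes lie in one block if $i<j$, and carry the damping factor $p^{-\eta/2}$ if $i=j$. Thus $\|F\|\ll1+n-j$.

With $q=\lfloor\Lambda/(32C_0)\rfloor$, the polynomial $F^q$ has length at most $T^{1/4}$. For any fixed $\mu>1$, we have $F^{2q}\le(2q/\mu)^{2q}(e^{\mu F}+e^{-\mu F})$. Hence (3.2) and (3.1) give
$$\mathsf E[f;\,\mathcal G_j(h),\,F>\Lambda/2]\ll\Big(\frac{4q}{\mu\Lambda}\Big)^{2q}e^{C_\mu(1+n-j)}\mathsf E_{\rm H}f.$$
For large $\mu$, the first factor is $O(e^{-(b+1)\Lambda})$. Integrating over $\Lambda$ completes the proof. ∎

## 5. High points

### 5.1. Covariances and random-walk estimates

Put $\xi_j=\ell\log X_j=e^{\gamma(j-n)}$. Suppose that $j\ge1$ and that $|\phi(\xi)|+|\xi\phi'(\xi)|\ll1$ on $[\xi_{j-1},\xi_j]$. The prime number theorem gives
$$\sum_{p\text{ in block }j}\frac{\phi(\ell\log p)}{p^{1+id}}=\int_{\xi_{j-1}}^{\xi_j}\phi(\xi)e^{-id\xi/\ell}\frac{d\xi}\xi+O\big((1+|d|)\exp(-ce^{j/2})\big).\tag{5.1}$$
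The integral is $O(H_0e^{-j}/|d|)$.

For $|d|\le4H$, define the *branching index* $J(d)$ to be $\lceil\log(H_0/|d|)\rceil$, clipped to $[0,n]$. The exception is $|d|>2$ in regime (E). There $J(d)$ is the largest $j\in[1,4\log s]$ with $|\sum_{p\text{ in block }j}p^{-1-id}|>e^{-j}$, or zero if there is none. Then, for $1\le j\le n$,
$$\operatorname{Var}_{\rm H}Y_j(h)=\gamma/2+O(e^{-j}),\qquad\operatorname{Cov}_{\rm H}(Y_j(h),Y_j(h+d))\ll e^{J(d)-j}\ \text{ if }j>J(d).\tag{5.2}$$

The number of $d\in\frac\ell4\mathbb Z$ with $J(d)=j$ is
$$\ll e^{n-j}+\mathbf 1_{\{\text{(E)},\ j\le4\log s\}}\,Ne^{2j}(X_{j-1}^{-1}+H^{-1}).\tag{5.3}$$
Indeed, the block sum has mean square $O(X_{j-1}^{-1}+H^{-1})$ in $d$, by the Montgomery–Vaughan theorem. For $j\le4\log s$, it varies by $o(e^{-j})$ over distances at most $\ell$.

Under $\mathsf P_{\rm G}$, let $V$ be the Gaussian walk from zero with steps of mean $-u/n$ and variance $\gamma/2$. Put $\lambda=2u/s\to\beta$ and $\alpha=u^2/(ns)\to m^2$. Up to time $j$, this walk has density $e^{-\alpha j-\lambda V_j}$ with respect to the centered walk. The definition of $u_T$ gives
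$$Ne^{-\alpha n}\sim\frac{\beta\sqrt{\pi s}}{\mathfrak a(m)}e^{-\beta x}\ \text{ in (E)},\qquad Ne^{-\alpha n}\sim2s^{3/2}e^{-2x}\ \text{ in (B)}.\tag{5.4}$$
In (B), we also have $e^{-\alpha j}\ll e^{-j}(1+j)^{3/2}$ for $j\le n$.

Let $\mathcal A^a$ be the $a$-neighborhood of a set of paths $\mathcal A$ in the supremum norm. The form $V_0(h)$ has bounded norm. Thus Lemma 3.4 and (5.2) show that the weight $f=e^{-\mu\operatorname{dist}(V(h),\mathcal A)}$ satisfies
$$\mathsf E_{\rm H}f\asymp\int_0^\infty\mu e^{-\mu a}\,\mathsf P_{\rm G}(\mathcal A^a)\,da.\tag{5.5}$$

Let $p_j(a,a')$ be the transition density of the centered walk killed below zero. We use
$$p_j(a,a')\ll(1+a)(1+a')j^{-3/2},\qquad j^{3/2}p_j(a,a')\to\mathcal U(a)\mathcal U(a'),\tag{5.6}$$
where $\mathcal U$ is positive and the limit, as $j\to\infty$ and $\gamma\to1$, is locally uniform. The limit is Theorem 5.1 of Caravenna and Chaumont (2013). For the bound, cut the walk into three equal parts. Use the survival bound $O((1+a)j^{-1/2})$ on the outer parts and the Gaussian density bound on the middle part.

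Write $j^*=\min(j,n-j)$ and $\psi(j)=10\log(1+j^*)$. In regime (B), applying (5.6) on $[0,i]$ and on $[i,j]$ gives, for $a,z\ge0$ and $i\le j\le n$,
$$\mathsf P_{\rm G}\Big(\max_{k\le j}V_k\le z,\ V_i\ge-z,\ V_j\ge-a\Big)\ll\frac{e^{C(n-j)}}N\,\frac{e^{\lambda a}(1+a+z)^5}{(1+i^*)^{3/2}}.\tag{5.7}$$

### 5.2. High points obey a barrier

For an integer $A\ge1$, put $\omega_j=A+(n-j)^{2/3}$ in (E) and $\omega_j=A-\psi(j)$ in (B). Let
$$\mathcal R_A=\{V_j\le\omega_j\text{ for all }0\le j\le n,\ V_n\ge-A\}.$$
Fix a real $y$. Call $h\in\frac\ell4\mathbb Z\cap[-2H,2H]$ *high* if $\max_{|v|\le1/8}\Gamma_h(v)>y$.

**Lemma 5.1.** *Under the hypotheses of Proposition 4.2, there are $\varepsilon_A\to0$ such that, with probability at least $1-\varepsilon_A-o(1)$, every high $h$ satisfies $\mathcal G_n(h)$ and $V(h)\in\mathcal R_A$.*

*Proof.* By Markov's inequality, $\mathcal G_0(h)$ holds for all $h$ with probability $1-o(1)$.

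**Step 1. A one-point bound.** Fix $\beta<b'<b''<b$. Suppose that a set $\mathcal A$ of paths of length $j$ satisfies
$$\mathsf P_{\rm G}(\mathcal A^a,\ V_j\ge-a)\le\varrho\,e^{b'a}\quad\text{for all }a\ge0.$$
As in (5.5), the weight $f=\exp(-b''\max\{\operatorname{dist}(V,\mathcal A),-V_j\})$ has $\mathsf E_{\rm H}f\ll\varrho$.

At a high point, $\Xi_j\gg e^{-V_j}$. If in addition $V\in\mathcal A$, then $f(1+\Xi_j)^{b''}\gg1$. Propositions 4.2 and 3.3, with Hölder's inequality, therefore give
$$\mathsf P(h\text{ high},V\in\mathcal A,\mathcal N,\mathcal G_n)\ll\varrho\quad(j=n),$$
$$\mathsf P(h\text{ high},V\in\mathcal A,\mathcal N,\mathcal G_j\setminus\mathcal G_{j+1})\ll_q\varrho L_j^{-q}\quad(j<n).$$

There are $O(N)$ lattice points. It thus suffices to obtain $\varrho\ll e^{C(n-j)}/N$ for $j<n$, and to make $N\varrho$ small for the paths outside $\mathcal R_A$ when $j=n$.

**Step 2. Regime (E).** By (5.4), $\mathsf P_{\rm G}(V_j\ge-a)\ll e^{C(n-j)+\lambda a}/N$. This handles $j<n$. For $j=n$ and $a\ge A/4$, it gives the gain $e^{-cA}$, since $\lambda<b'$.

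For $a<A/4$, either $V_n>A/4$, which gains $e^{-\lambda A/4}$, or $|V_n|\le A/4$ and some $V_{n-k}$ is at least $3A/4+k^{2/3}$. Given the endpoint, the last event has probability at most
$$\sum_{k\ge1}\exp\big(-(A/2+k^{2/3})^2/2k\big),$$
which tends to zero as $A\to\infty$.

**Step 3. Records in regime (B).** For $K\ge1$, let $\mathcal B_i=\{V_i=\max_{k\le i}V_k\ge K+\psi(i)\}$. Reversing time and using (5.6),
$$\mathsf P_{\rm G}(\mathcal B_i^a)\ll e^{-i}e^{3a-K-\psi(i)}.$$
Cover $[-2H,2H]$ by $O(e^i)$ intervals $I$ of length $1/\log X_i$. Fix $h_0\in I$, and let $f=e^{-4\operatorname{dist}(V(h_0),\mathcal B_i)}$. If some $h\in I$ satisfies $V(h)\in\mathcal B_i$, Jensen's inequality gives
$$1\le\frac1{|I|}\int_If\exp\Big(4|I|\sum_{k\le i}|Y_k'(h')|\Big)dh'.$$
Each integrand is a weight, and it is tame if $\mathcal G_i(h)$ holds. By Lemma 3.1, its Haar mean is $O(\mathsf E_{\rm H}f)$, since $\|\,|I|Y_k'(h')\|\ll e^{k-i}$.

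Apply Proposition 3.3(a) and (5.5), and sum over $I$ and $i$. Outside an event of probability $O(e^{-K})$, no pair $(h,i)$ satisfies both $\mathcal G_i(h)$ and $V(h)\in\mathcal B_i$.

**Step 4. Conclusion in regime (B).** Outside that event, a path satisfying $\mathcal G_j(h)$ lies in one of the sets
$$\mathcal C_i=\Big\{V_i=\max_{k\le j}V_k\le K+\psi(i)\Big\},\qquad i\le j.$$
By (5.7) with $z=K+\psi(i)+2a$, the set $\mathcal C_i$ admits
$$\varrho\ll_KN^{-1}e^{C(n-j)}(1+\psi(i))^5(1+i^*)^{-3/2}.$$
These bounds are summable in $i$, which handles $j<n$.

For $j=n$, the indices with $i^*>r$ contribute arbitrarily little when $r$ is large. The remaining paths have $\max V\le K'=K+10\log(1+r)$. Such a path can leave $\mathcal R_A$ in two ways.

* Some $V_i$ exceeds $A-\psi(i)$. This forces $\psi(i)>A-K'$, and (5.7) with $z=K'+\psi(i)+a$ bounds $N\varrho$ by a tail of the same convergent series.
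* $V_n<-A$. Then only $a\ge A/2$ matters, and (5.7) with $i=0$ gives $N\varrho\ll_{K'}e^{-cA}$.

Choose $K$, then $r$, then $A$ large. ∎

### 5.3. Several high points

The remainder of Section 5 is unconditional. With $\mu=3\beta$, define the soft barrier $w_h=w^-w^+$ by
$$w^-=\exp\Big(-\mu\max_{j\le n/2}(V_j-\omega_j)_+\Big),\qquad w^+=\exp\Big(-\mu\max\Big\{\max_{j>n/2}(V_j-\omega_j),\,-A-V_n,\,0\Big\}\Big),$$
where $V=V(h)$. This is a weight. It equals one on $\mathcal R_A$, and
$$w_h\le\int_0^\infty\mu e^{-\mu a}\mathbf 1_{\{V\in\mathcal R_{A+a}\}}\,da.$$
Hence $\mathsf E_{\rm H}w_h\ll1/N$. Constants may now depend on $A$. Let $\mathscr L=\frac\ell4\mathbb Z\cap[-H+\ell,H-\ell]$.

**Lemma 5.2 (Adding a point).** *Let $f$ be a weight depending on the paths at $h_1,\dots,h_k\in\mathscr L$. For $0\le j\le n$,*
$$\sum_{h\in\mathscr L:\ \max_aJ(h-h_a)=j}\mathsf E_{\rm H}[fw_h]\ll(1+j^*)^{-2}\,\mathsf E_{\rm H}f.$$

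*Proof.* By (5.2) and Lemma 3.4, we may replace the increments of $V(h)$ after time $j$ by an independent Gaussian walk, at a bounded multiplicative cost. Thus
$$\mathsf E_{\rm H}[fw_h]\ll\mathsf E_{\rm H}f\cdot\sup\mathsf E_{\rm G}[w\mid V_0,\dots,V_j].$$

In (B), the event $\mathcal R_{A+a}$ requires $z=A+a-V_j\ge\psi(j)$. By (5.6), its conditional probability is
$$\ll e^{-(n-j)}e^{2\lambda(A+a)}(1+a)(1+z)e^{-\lambda z}.$$
Since $\mu>2\lambda$, the supremum is $O(e^{-(n-j)-\psi(j)})$. Now use (5.3).

In (E), Chernoff's bound shows that the supremum is $O(e^{-\alpha(n-j)+\lambda(n-j)^{2/3}})$. Since $\alpha\to m^2>1$, this suffices for $j>4\log s$. For $j\le4\log s$, replace all increments of $V(h)$ instead, at a cost $e^{Cj}$. Then $\mathsf E_{\rm H}[fw_h]\ll e^{Cj}N^{-1}\mathsf E_{\rm H}f$, and (5.3) again suffices. ∎

### 5.4. The Gaussian local limit

Fix integers $r\ge1$ and $R\ge2$. Given $V_0,\dots,V_r$, realize the later steps of the Gaussian walk as $\int_{\xi_{j-1}}^{\xi_j}(2\xi)^{-1/2}dB_1-u/n$. Define
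$$\Gamma(v)=V_n+\int_{\xi_r}^\infty\frac1{\sqrt{2\xi}}\Big\{\big(e^{-\xi/2}\cos v\xi-\mathbf 1_{\{\xi\le1\}}\big)dB_1+e^{-\xi/2}\sin v\xi\,dB_2\Big\}.\tag{5.8}$$
For a function $\Gamma$, write
$$\mathbf m(\Gamma)=\Big(\max_{|v|\le1/8}\Gamma(v),\ \max_{1/8\le v\le R+1/8}\Gamma(v)\Big).$$

**Lemma 5.3.** *There are a positive function $\Psi_r$ and a probability measure $\nu_R$ on $\mathbb R^2$ such that, for bounded Lipschitz $\chi$,*
$$N\,\mathsf E_{\rm G}[w\,\chi(\mathbf m(\Gamma))\mid V_0,\dots,V_r]\to e^{-\beta x}\,\Psi_r(V_0,\dots,V_r)\,\nu_R(\chi).$$
*Neither depends on $x$, and $\nu_R$ does not depend on $r$. The function $\log\Psi_r$ is $2\mu$-Lipschitz in the supremum norm. The convergence is locally uniform, with a majorant $C_r\exp(2\mu\max_{j\le r}|V_j|)$.*

*Proof.* Changing the initial path by at most $a$ changes $w$ by a factor at most $e^{2\mu a}$. This gives the Lipschitz bound and reduces the last assertion to pointwise convergence.

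Lemma 3.1 also holds for Gaussian blocks. Applied to the integrals in (5.8) and their derivatives in $v$, it shows that $\mathbf m(\Gamma)-(V_n,V_n)$ has bounded mean under the weight $w$. It also shows that deleting the range $\xi\le\xi_{n-r'}$ from (5.8) costs $O(e^{-r'})$ in this mean. Pass to the centered walk, and note that $e^{-\lambda V_n}w^+\ll e^{-c|V_n|}$.

**Step 1. Regime (E).** Condition on $V_n=z$, whose density is asymptotic to $(\pi s)^{-1/2}$. The probability of crossing the barrier before time $n-r'$ is $O(\sum_{k\ge r'}e^{-ck^{1/3}})$. The last $r'$ increments converge to those of the unconditioned walk. By (5.4), the limit exists, and
$$\Psi_r\,\nu_R(\chi)=\frac{e^{m^2r+\beta V_r}}{\mathfrak a(m)}\int_{\mathbb R}\beta e^{-\beta z}\,\mathsf E\big[w^+\chi(\mathbf m(z+\Gamma^*))\big]\,dz.\tag{5.9}$$
Here $\Gamma^*$ is the integral in (5.8) taken over $(0,\infty)$, with $B_1$ given the drift $\beta(2\xi)^{-1/2}d\xi$ on $(0,1]$. The weight $w^+$ is evaluated on the corresponding backward walk from $z$.

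**Step 2. Regime (B).** Fix $r'>r$. Define $w'$ by deleting the times $r'\le j\le n-r'$ from the maxima in $w$, and multiplying by the indicator that $V_j\le0$ at those times. Then $w=w'$ unless $V_j>-\psi(j)$ at one of them. Both $w$ and $w'$ are at most
$$\int_0^\infty\mu e^{-\mu a}\mathbf 1_{\{\max V\le A+a,\ V_n\ge-A-a\}}\,da.$$
By (5.7) for the walk started at time $r$, the conditional mean of $N|w-w'|$ tends to zero as $T\to\infty$ and then $r'\to\infty$.

For $w'$ and the truncated profile, apply the Markov property at times $r'$ and $n-r'$. By (5.4), (5.6) and dominated convergence, the limit has the product form $e^{-2x}\Psi_{r,r'}\,\nu_{R,r'}(\chi)$, where $\nu_{R,r'}$ is a probability measure independent of $r$. Taking $\chi=1$ shows that $\Psi_{r,r'}$ converges to some $\Psi_r$ as $r'\to\infty$.

To see that $\Psi_r>0$, start from the zero path. By (5.6), the event $\{\max V\le0,\ V_n\ge-1\}$ has probability $\gg1/N$. By (5.7), most of it lies in $\mathcal R_A$ when $A$ is large. Changing $A$ or the initial path changes $w$ by a bounded factor, so $\Psi_r>0$ in all cases.

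It follows that $\nu_{R,r'}(\chi)$ converges for every $\chi$. These measures are tight by the bounds at the start of the proof, so they converge to a probability measure $\nu_R$. ∎

## 6. The probability of no exceedances

### 6.1. Factorial moments

Choose $y$ so that none of the measures $\nu_R$, for any $A$ and $R$, charges $\{y\}\times\mathbb R$ or $\mathbb R\times\{y\}$. We also require $\nu_2((y,\infty)\times\mathbb R)>0$ for $A=1$. The first condition excludes only countably many $y$, and the second holds for all sufficiently negative $y$. In (E), (5.9) allows $y=0$.

Attach independent uniform variables $\upsilon_h\in[0,1]$ to the lattice points. Call $h$ *retained* if $\mathcal G_n(h)$ holds and $\upsilon_h\le w_h$. With $\mathcal O=(y,\infty)\times(-\infty,y]$, let
$$W_{A,R}=\#\{h\in\mathscr L:\ h\text{ is retained and }\mathbf m(\Gamma_h)\in\mathcal O\}.$$
Distinct counted points are more than $R\ell$ apart. The count decreases in $R$ and increases in $A$.

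In regime (B), the processes $v\mapsto V_j(Hv)+j$ converge jointly under $\mathsf P_{\rm H}$, in $C[-1,1]$, to a *coarse field* $(\Phi_j)_{j\ge0}$ with independent increments in $j$. For constant $H$,
$$\Phi_j(v)=-\sum_{\log p\le e^j/H}\log|1-U_pp^{-1/2-iHv}|.$$
For $H\to0$, Lindeberg's theorem and the bounded variance of the derivative give
$$\Phi_j(v)=\int_0^{e^j}(2\xi)^{-1/2}\{(\cos v\xi-\mathbf 1_{\{\xi\le1\}})dB_1+\sin v\xi\,dB_2\}.$$
In this case $\widehat G_T$ converges jointly to an independent standard normal variable. By Proposition 3.3(c) with $f=1$, the finite-dimensional limits under $\mathsf P$ are the same.

Let $\mathcal F_r$ be generated by $\Phi_0,\dots,\Phi_r$ and the limit of $\widehat G_T$. In regime (E), let $\mathcal F_r$ be trivial.

Put $z_h=\mathsf E_{\rm G}[w\mid V_0(h),\dots,V_r(h)]$. By Lemma 5.3, $\sum_{h\in\mathscr L}z_h$ converges under $\mathsf P_{\rm H}$, with all moments, to $e^{-\beta x}Z_{A,r}$. In (B),
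$$Z_{A,r}=2\int_{-1}^1\Psi_r(\Phi_0(v),\dots,\Phi_r(v)-r)\,dv.$$
In (E), the Kronecker–Weyl theorem shows that $Z_{A,r}$ is the constant $4\lim_T\mathsf E_{\rm H}\Psi_r(V_0,\dots,V_r)$.

**Proposition 6.1.** *There is a variable $Z_A\ge0$, independent of $x$, which is a function of the coarse field in (B) and a constant in (E), with the following property. Consider any subsequence along which the counts $W_{A,R}$, the variable $\widehat G_T$ and, in (B), the values $V_j(Hv)$ at rational $v$ converge jointly in law. In the limit, $W_A=\lim_{R\to\infty}W_{A,R}$ is conditionally Poisson given $\mathcal F_\infty$, with mean $e^{-\beta x}Z_A$.*

*Proof.* **Step 1. Close tuples.** Iterating Lemma 5.2 gives
$$\sum_{\mathbf h\in\mathscr L^k}\mathsf E_{\rm H}\prod_aw_{h_a}\ll_k1.\tag{6.1}$$
By Proposition 3.3(a), all moments of $W_{A,R}$ are therefore bounded.

Call $\mathbf h$ *separated* if $J(h_a-h_{a'})\le r/2$ for all $a\ne a'$. A counted tuple has all its branching indices at most $n-\log R+O(1)$. If it is not separated, one of the points added in the iteration has its index $j$ between $r/2$ and this bound. Such tuples contribute $O_k(1/r+1/\log R)$ to the $k$th factorial moment.

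By Lemma 3.4, $z_h\asymp\mathsf E_{\rm H}[w_h\mid\text{blocks}\le r]$, and $z_h$ is a weight. The same iteration thus applies to $\prod_az_{h_a}$. It gives $\mathsf EZ_{A,r}^k\ll_k1$ uniformly in $r$, and bounds the nonseparated part of the sum by $O_k(1/r)+o(1)$. Here the tuples with an index above $n/2$ are negligible, because each contributes $O_r(N^{-k})$.

**Step 2. Separated tuples.** Let $0\le g\le1$ be a Lipschitz function of $\widehat G_T$ and finitely many values $V_j(Hv)$ with $j\le r$. In (E), take $g=1$. For a separated tuple, put $f=\prod_aw_{h_a}$. By Proposition 3.3, its contribution to $\mathsf E[g\,(W_{A,R})_k]$ is
$$\mathsf E_{\rm H}f\cdot\Big(\mathsf Q_f\Big[g\prod_a\mathbf 1_{\mathcal O}(\mathbf m(\Gamma_{h_a}))\Big]+o(1)\Big).$$
Bound $\mathbf 1_{\mathcal O}$ above and below by Lipschitz functions $\chi$, with $\nu_R(\chi)$ close to $c_R=\nu_R(\mathcal O)$. Then make the following replacements.

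1. Replace $\log|\zeta|$ by $\Re\mathcal S_{n+\Delta}$, using Proposition 4.1.
2. Replace the two maxima by maxima on a finite net, using Proposition 3.3(b) for the derivative in $v$.
3. Replace $\mathsf Q_f$ by the Haar law weighted by $f$, using Proposition 3.3(c).
4. Replace the blocks above $r$ by $k$ independent copies of the model (5.8), using Lemma 3.4.
5. Undo the first two approximations in the Gaussian model, using Lemma 3.1.

Replacements 1, 2 and 5 cost an arbitrarily small multiple of $\mathsf E_{\rm H}f$, independently of $r$.

In replacement 4, the covariance error in block $j$ is $O(e^{r/2-j})$. This follows from (5.1) and (5.2), except for cross-covariances involving $\Gamma_h-V_n(h)$ in blocks $j\le n/2$. Those are trivially $O(e^{j-n})$. The total cost is $O(e^{-r/6})\,\mathsf E_{\rm H}f$. The blocks up to $r$ contribute $o(1)$ to $\Gamma_h-V_n(h)$.

By Lemma 5.3, the resulting conditional expectation is $\prod_az_{h_a}(\nu_R(\chi)+o(1))$. Summing with (6.1) and Step 1, we obtain
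$$\limsup_T\Big|\mathsf E[g\,(W_{A,R})_k]-\mathsf E\big[g\,(c_Re^{-\beta x}Z_{A,r})^k\big]\Big|\le\varepsilon_{k,R}(r)+\frac{C_k}{\log R}.$$
Here $\varepsilon_{k,R}(r)\to0$ as $r\to\infty$, and the right side does not depend on $g$.

**Step 3. Passage to the limit.** Along the subsequence, the last display bounds the $L^1$ distance between $\mathsf E[(W_{A,R})_k\mid\mathcal F_r]$ and $(c_Re^{-\beta x}Z_{A,r})^k$. Let $r\to\infty$ and then $R\to\infty$, and put $c=\lim_Rc_R$. Martingale convergence and the moment bounds give
$$(c\,e^{-\beta x}Z_{A,r})^k\to\mathsf E[(W_A)_k\mid\mathcal F_\infty]\quad\text{in }L^1.$$
The case $k=1$ shows that $Z_A=\lim_rcZ_{A,r}$ exists, and it does not depend on the subsequence or on $x$. The conditional factorial moments of $W_A$ are then $(e^{-\beta x}Z_A)^k$. These determine the Poisson law. ∎

### 6.2. Proof of Theorems 2.1 and 2.2

Write $\widetilde M_T=M_T-G_T-u_T$. The variables $Z_A$ increase with $A$; let $Z$ be their limit.

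**Step 1. The limiting law.** If $\widetilde M_T\le x+y$, then $W_{A,R}=0$. Letting $R\to\infty$ and then $A\to\infty$ in Proposition 6.1 gives, unconditionally,
$$\limsup\mathsf P(\widetilde M_T\le x+y)\le\mathsf E\exp(-Ze^{-\beta x}).$$

Now assume the hypotheses of Proposition 4.2. By Lemma 5.1, every high point is retained with probability at least $1-\varepsilon_A-o(1)$. Since $\mathsf E_{\rm H}w_h\ll1/N$, with probability $1-o(1)$ no retained point lies within $(R+2)\ell$ of $\pm H$.

On these events, if $\widetilde M_T>x+y$, the last high point of $\mathscr L$ is counted by $W_{A,R}$. This gives the reverse inequality. The same argument with a test function of $\widehat G_T$ gives the joint convergence.

**Step 2. Nondegeneracy.** By Lemma 5.1, the number of high points is tight. It dominates every $W_{A,R}$, so $Z<\infty$ almost surely.

For $A=1$, consider the number of retained high points in $\mathscr L$. Its second moment is bounded by (6.1). Its mean is bounded below, by the case $k=1$ of Step 2 of Proposition 6.1 with $(y,\infty)\times\mathbb R$ in place of $\mathcal O$. This uses the choice of $y$ and $\mathsf EZ_{1,r}\asymp1$. The Cauchy–Schwarz inequality gives $\liminf\mathsf P(\widetilde M_T>x+y)>0$. Hence $\mathsf P(Z>0)>0$.

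In regime (B), changing finitely many increments of the coarse field changes $Z_{A,r}$ by a factor bounded uniformly in $r$, by the Lipschitz bound in Lemma 5.3. Thus each $\{Z_A=0\}$ is a tail event, and so is $\{Z=0\}$. Kolmogorov's zero–one law gives $Z>0$ almost surely. Replacing $Z$ by $e^{2y}Z$ proves Theorem 2.2.

**Step 3. The constant in regime (E).** By Mertens' theorem,
$$e^{-m^2r}\prod_{\log p\le e^r}\mathsf E|1-Up^{-1/2}|^{-2m}\to\mathfrak a(m)e^{m^2\gamma_{\rm E}},$$
where $\gamma_{\rm E}$ is Euler's constant. Insert this in (5.9), and let $R\to\infty$ and then $A\to\infty$, so that $w^+\uparrow1$. Integrating in $z$ gives
$$Z=4e^{m^2\gamma_{\rm E}}\,\mathsf E\Big[\Big(\sup_{|v|\le1/8}e^{\beta\Gamma^*(v)}-\sup_{v\ge1/8}e^{\beta\Gamma^*(v)}\Big)_+\Big].$$
A Gaussian computation gives
$$\log\mathsf Ee^{\beta\Gamma^*(0)}=m^2\int_0^\infty\big(e^{-\xi}-\mathbf 1_{\{\xi\le1\}}\big)\frac{d\xi}\xi=-m^2\gamma_{\rm E}.$$
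After tilting by $e^{\beta\Gamma^*(0)}$, the total drift of $B_1$ is $\beta e^{-\xi/2}(2\xi)^{-1/2}d\xi$. Hence $\Gamma^*-\Gamma^*(0)$ has the law of $D$, and $Z=\kappa_\theta$.

For every $\theta>0$, condition (iii) holds with $\delta=t^2$ and $H=(\log T)^\theta$. Step 2 therefore shows that $0<\kappa_\theta<\infty$. This proves Theorem 2.1. ∎

## 7. The critical line: proof of Corollary 2.3

Let $H=(\log T)^\theta$, and let $\delta\to\infty$ with $\delta=o(t)$. Write $M^-$ and $M^+$ for the maxima on the line $\sigma$ over $|h|\le H/2$ and $|h|\le2H$, each minus $G_T$. Their recenterings in Theorems 2.1 and 2.2 are $v_T+O(\log\delta)$. By (3.2), the corresponding small-prime terms differ from $G_T$ by $O_{\mathsf P}(1)$.

**Step 1. From the critical line to $\sigma$.** Use the mean square of $\zeta$ and subharmonicity on discs of radius $1/\log T$. With probability $1-o(1)$, they give $\log|\zeta(z)|-G_T\le Ct$ for $1/2\le\Re z\le1$ and $|\Im z-\tau|\le H$.

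Apply the maximum principle in half-discs of radius $\min(H,1)/2$ centered on the critical line. From the point at distance $\eta$ from the center, the arc has harmonic measure $O(\eta/\min(H,1))=o(1/t)$. Thus, with probability $1-o(1)$,
$$M^-\le(\mathcal M_T(\theta)-G_T)_++o(1).\tag{7.1}$$

**Step 2. From $\sigma$ to the critical line.** The functional equation gives $|\zeta(1-\sigma+i\tau')|\ll e^\delta|\zeta(\sigma+i\tau')|$ for $\tau'\asymp T$. Apply the maximum principle in the rectangle $1-\sigma\le\Re z\le\sigma$, $|\Im z-\tau|\le2H$.

From $1/2+i\tau+ih$ with $|h|\le H$, the horizontal sides have harmonic measure $O(e^{-cH/\eta})$. On them, $\log|\zeta|-G_T\le\log T$ with probability $1-o(1)$. Hence, with probability $1-o(1)$,
$$\mathcal M_T(\theta)-G_T\le(M^+)_++\delta+O(1).\tag{7.2}$$

**Step 3. Tightness.** Let $y_T\to\infty$ be arbitrary, and choose $\delta=\sqrt{\min(y_T,t)}$. By (7.1), Theorem 2.2 and the unconditional part of Theorem 2.1,
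$$\mathsf P(\mathcal M_T(\theta)-G_T-v_T<-y_T)\to0.$$
If $\theta<3$ or RH holds, (7.2) likewise gives $\mathsf P(\mathcal M_T(\theta)-G_T-v_T>y_T)\to0$. Since $y_T$ is arbitrary, the corollary follows. ∎

## References

Aïdékon, E. (2013). Convergence in law of the minimum of a branching random walk. *Ann. Probab.* 41, 1362–1426.

Amzallag, E., Arguin, L.-P., Bailey, E., Hui, K., Rao, R. (2024). Evidence of random matrix corrections for the large deviations of Selberg's central limit theorem. *Exp. Math.* 33, 123–135.

Arguin, L.-P., Bailey, E. (2023). Large deviation estimates of Selberg's central limit theorem and applications. *IMRN* 2023, 20574–20612.

Arguin, L.-P., Bailey, E., Roberts, A. (2026). Conditional upper bounds for large deviations and moments of the Riemann zeta function. arXiv:2604.25579.

Arguin, L.-P., Belius, D., Bourgade, P., Radziwiłł, M., Soundararajan, K. (2019). Maximum of the Riemann zeta function on a short interval of the critical line. *Comm. Pure Appl. Math.* 72, 500–535.

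Arguin, L.-P., Bourgade, P., Radziwiłł, M. (2020, 2023). The Fyodorov–Hiary–Keating conjecture. I, II. arXiv:2007.00988, arXiv:2307.00982.

Arguin, L.-P., Hamdan, J. (2026). The Fyodorov–Hiary–Keating conjecture on mesoscopic intervals. *Ann. Probab.* 54, 2173–2215.

Arguin, L.-P., Ouimet, F., Radziwiłł, M. (2021). Moments of the Riemann zeta function on short intervals of the critical line. *Ann. Probab.* 49, 3106–3141.

Bramson, M., Ding, J., Zeitouni, O. (2016). Convergence in law of the maximum of the two-dimensional discrete Gaussian free field. *Comm. Pure Appl. Math.* 69, 62–123.

Caravenna, F., Chaumont, L. (2013). An invariance principle for random walk bridges conditioned to stay positive. *Electron. J. Probab.* 18. arXiv:1204.6148.

Fyodorov, Y. V., Hiary, G. A., Keating, J. P. (2012). Freezing transition, characteristic polynomials of random matrices, and the Riemann zeta function. *Phys. Rev. Lett.* 108, 170601.

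Harper, A. J. (2013). Sharp conditional bounds for moments of the Riemann zeta function. arXiv:1305.4618.

Heap, W., Radziwiłł, M., Soundararajan, K. (2019). Sharp upper bounds for fractional moments of the Riemann zeta function. *Q. J. Math.* 70, 1387–1396.

Hughes, C. P., Young, M. P. (2010). The twisted fourth moment of the Riemann zeta function. *J. Reine Angew. Math.* 641, 203–236.

Montgomery, H. L., Vaughan, R. C. (1974). Hilbert's inequality. *J. London Math. Soc.* (2) 8, 73–82.

Najnudel, J. (2018). On the extreme values of the Riemann zeta function on random intervals of the critical line. *Probab. Theory Related Fields* 172, 387–452.

O'Brien, G. L. (1987). Extreme values for stationary and Markov sequences. *Ann. Probab.* 15, 281–291.

Ouimet, F. (2026). Convergence in law of the maximum of the Riemann zeta function on expanding intervals near the critical line. arXiv:2611.01905.

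Paquette, E., Zeitouni, O. (2025). The extremal landscape for the CβE ensemble. *Forum Math. Sigma* 13, e1.

Radziwiłł, M., Soundararajan, K. (2017). Selberg's central limit theorem for $\log|\zeta(1/2+it)|$. *Enseign. Math.* 63, 1–19.

Selberg, A. (1946). Contributions to the theory of the Riemann zeta-function. *Arch. Math. Naturvid.* 48, 89–155.

Soundararajan, K. (2009). Moments of the Riemann zeta function. *Ann. of Math.* 170, 981–993.
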